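\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\def\CC{{\bf C}} \def\RR{{\bf R}} \def\QQ{{\bf Q}} \def\ZZ{{\bf Z}}
\def\Qb{\overline{\bf Q}} \def\PP{{\bf P}^1} \def\Gm{{\bf G}_m}
\def\g{\mathfrak g} \def\B{\mathfrak B}
\def\cP{\mathcal P} \def\cF{\mathcal F} \def\cE{\mathcal E}
\def\cH{\mathcal H} \def\cA{\mathcal A} \def\cM{\mathcal M}
\def\T{\mathsf T} \def\R{\mathsf R}
\def\Aut{{\rm Aut}} \def\Int{{\rm Int}} \def\Out{{\rm Out}}
\def\Hom{{\rm Hom}} \def\Sol{{\rm Sol}}

\title{On the Inverse Problem of Differential Galois Theory for Picard--Fuchs Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
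We determine the Galois groups of the linear differential equations over $C(x)$ that come from geometry. A linear algebraic group $G$ occurs if and only if $G^0$ has no nontrivial character, and the finite extension with group $G/G^0$ may be prescribed. Every connected semisimple group occurs for such an equation whose only singular points are $0$, $1$ and $\infty$.
\end{abstract}

\noindent{\it Keywords:} Differential Galois theory, inverse problem, Picard--Fuchs equations, Hecke operators, spherical functions.

\medskip
\noindent{\it 2020 Mathematics Subject Classification:} 34M50 (primary), 12H05, 14D05, 14D24 (secondary).

\section{Introduction}

Let $C$ be an algebraically closed field of characteristic zero. Tretkoff and Tretkoff (1979) for $C=\CC$, Mitschi and Singer (1996) for connected groups, and Hartmann (2005) in general showed that every linear algebraic group is a differential Galois group over $C(x)$. Cook, Mitschi and Singer (2005) gave a direct construction for finite extensions of products of simple groups of types ${\rm A}_\ell$, ${\rm C}_\ell$, ${\rm D}_\ell$, ${\rm E}_6$ and ${\rm E}_7$. Feng and Wibmer (2022) solved all differential embedding problems of finite type over $C(x)$, and Bell and Wibmer (2026) did so for regular singular equations with prescribed singular points.

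These constructions use irregular singularities, irrational exponents or the specialization of transcendental parameters. They do not tell us which groups belong to the equations satisfied by period integrals. Following Andr\'e (1989), call an equation over $C(x)$ {\em geometric} if each of its irreducible factors occurs in the Gauss--Manin connection of a smooth projective variety over $C(x)$. Such an equation is regular singular with rational exponents, and for $C=\Qb$ it is given by a $G$-operator in the sense of Siegel's $G$-functions.

The inverse problem for geometric equations is the function field form of the question of Serre (1994, 8.8) on exceptional motivic Galois groups, and it has been studied one simple group at a time. Hypergeometric equations give the classical groups in their standard representations (Beukers and Heckman, 1989). Dettweiler and Reiter (2010) obtained ${\rm G}_2$, and Yun (2014a) obtained the adjoint groups ${\rm G}_2$, ${\rm E}_7$ and ${\rm E}_8$. The last exceptional type, ${\rm E}_6$, was found by Kr\"amer, Litt and Maculan (2026), over covers of the moduli space of cubic threefolds. In this paper we solve the problem over $C(x)$ for all groups.

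\begin{thm}\label{main}
A linear algebraic group $G$ over $C$ is the Galois group of a geometric equation over $C(x)$ if and only if $G^0$ has no nontrivial character. In that case, for any Galois extension $K$ of $C(x)$ with group $G/G^0$, the equation can be chosen so that the fixed field of $G^0$ is $K$, with the given action.
\end{thm}

\begin{thm}\label{three}
Every connected semisimple group is the Galois group of a geometric equation with singular points in $\{0,1,\infty\}$. More generally, let $G$ be connected without nontrivial characters and let $\Sigma\subset\PP(C)$ be finite. If $G$ is the Galois group of a regular singular equation with singular points in $\Sigma$, then it is the Galois group of a geometric one with singular points in $\Sigma$.
\end{thm}

The necessity of the condition in Theorem~\ref{main} is due to Deligne (1971). For the converse we must realize each simply connected simple group over a rational curve, compatibly with all its outer automorphisms, including triality.

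We use the method of rigid automorphic data of Heinloth, Ng\^o and Yun (2013) and Yun (2014a, 2014b). Our main datum is a variant of Yun's in which a generic character is imposed, as in Kamgarpour and Yi (2021) and Jakob and Yun (2022). The local systems are extracted with the excursion operators of Lafforgue (2018). The main new step is the calculation of their monodromy groups. We read off the roots of the group from the poles, in the parameters, of the expansion of a real period integral. F\ae rgeman (2024) uses the geometric Langlands correspondence in the opposite direction, to study the geometric origin of a given rigid local system; we do not use his results.

Section 2 reduces both theorems to a statement about simple Lie algebras, Proposition~\ref{blocks}. Section 3 gives a criterion for a moduli stack of bundles to produce geometric local systems. Section 4 applies it to the Chevalley involution and proves most cases of the proposition. Section 5 treats the remaining cases, which are of types A and D.

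\section{Equivariant Local Systems}

The data in the two theorems are defined over a countable algebraically closed field, and Galois groups are compatible with extension of algebraically closed constants. We may therefore assume $C\subset\CC$. Varieties are defined over $C$, and fundamental groups are topological. The {\em monodromy group} of a homomorphism is the Zariski closure of its image, and {\em dense} means Zariski dense.

A local system on a curve is {\em geometric} if, on a dense open set, each of its composition factors occurs in the cohomology of a smooth projective family. We use the following standard facts.
\begin{enumerate}
\item[(G1)] Geometric local systems are stable under tensor products and nonconstant pullbacks. A local system is geometric if its pullback to some finite cover is.
\item[(G2)] Suppose a complex on a curve is obtained from local systems with finite monodromy by inverse and direct images, tensor products and intermediate extensions. Then its cohomology sheaves are generically geometric. This follows from resolution of singularities and Beilinson, Bernstein and Deligne (1982, 6.2).
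\item[(G3)] A semisimple geometric local system comes from a geometric equation defined over $C$, because irreducible differential modules remain irreducible under extension of $C$. The Galois group of this equation becomes the monodromy group over $\CC$.
\end{enumerate}

\begin{defin}
Let $\g$ be a semisimple Lie algebra and $Z$ a curve. A homomorphism $\pi_1(Z)\to\Aut(\g)$ is {\em strongly geometric} if, on a subgroup of finite index, it lifts to a homomorphism $\rho$ into the simply connected group of $\g$ such that $V\circ\rho$ is geometric for every representation $V$.
\end{defin}

\begin{prop}\label{blocks}
Let $\g$ be a simple Lie algebra. The following hold over $\Qb$.
\begin{enumerate}
\item There are infinitely many strongly geometric homomorphisms from $\pi_1(\PP-\{0,1,\infty\})$ to $\Int(\g)$ with dense image, no two conjugate under $\Aut(\g)$.
\item There is an action of $\Out(\g)$ on $\PP$, free on a dense open set $X$, such that the natural map $\pi_1(X/\Out(\g))\to\Out(\g)$ lifts to a strongly geometric homomorphism into $\Aut(\g)$ with dense image.
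\end{enumerate}
\end{prop}

This is proved in Sections 4 and 5. We now deduce the theorems from it. The next lemma adapts the equivariant interpolation of Mitschi and Singer (2002), Hartmann (2005) and Cook, Mitschi and Singer (2005). We interpolate maps to $\PP$, since pullback preserves geometric origin.

\begin{lem}\label{reductive}
Let $R$ be a group with $R^0$ semisimple and $K$ a Galois extension of $C(x)$ with group $A=R/R^0$. Then some geometric equation over $C(x)$ has Galois group $R$, with $K$ as the fixed field of $R^0$.
\end{lem}

\begin{proof}
Let $Z$ be the complete curve of $K$ and $\g$ the Lie algebra of $R$. Let $\g_1,\dots,\g_r$ represent the $A$-orbits of simple factors of $\g$, with stabilizers $A_i$. Proposition~\ref{blocks}.2 gives open sets $X_i\subset\PP$, and $A_i$ acts on $\PP$ through $\Out(\g_i)$. Since the monodromy on $X_i$ is dense, some puncture $y_i$ has nontrivial local monodromy.

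The $A_i$-equivariant maps $Z\to\PP$ are the rational points of a conic over $K^{A_i}$. By Tsen's theorem this conic is a projective line, so it satisfies weak approximation. Choose $q_1,\dots,q_r\in Z$ in distinct free $A$-orbits. We can then find equivariant maps $p_i$ that are unramified at $q_i$, send $q_i$ to $y_i$, and send all points of $\bigcup_jAq_j$ outside $A_iq_i$ into $X_i$.

Pullback by $p_i$ gives a local system of Lie algebras $\g_i$ on an open part of $Z/A_i$. Take the sum of the direct images of these on $\PP-\Sigma$, for a suitable finite $\Sigma\neq\emptyset$. Its monodromy is a strongly geometric homomorphism from $\Pi=\pi_1(\PP-\Sigma)$ to $\Aut(\g)$ lifting $\Pi\to A\to\Out(\g)$. On $Z$ it splits into simple factors, each with dense monodromy in its adjoint group. Each factor has nontrivial local monodromy at some point $aq_i$ where all the others have trivial local monodromy. By Goursat's lemma the monodromy group on $Z$ is $\Int(\g)$.

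The map $R\to\Aut(\g)\times_{\Out(\g)}A$ is surjective with finite kernel, and $\Pi$ is free. We therefore obtain a lift $\Pi\to R(\CC)$, and its image is dense. On a subgroup of finite index it comes from the lift to the simply connected group. Now apply (G1) and (G3) to a faithful representation of $R$.
\end{proof}

The passage to unipotent extensions is well known (compare Mitschi and Singer, 1996). We include the form we need.

\begin{lem}\label{unipotent}
Let $G=R_u\rtimes R$ be a Levi decomposition, and let $m_V$ be the multiplicity of the irreducible $R$-module $V$ in $R_u/[R_u,R_u]$. Let $\cP$ be an $R$-bundle on $Z=\PP-\Sigma$, $\Sigma\ne\emptyset$, with a regular singular connection whose Galois group is $R$. Then $\cP$ lifts to a $G$-bundle with connection on $Z$ and Galois group $G$ if and only if
\begin{equation}\label{bound}
m_V\le(|\Sigma|-2)\dim V+\dim V^R\quad\mbox{for all }V.
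\end{equation}
\end{lem}

\begin{proof}
By the Euler characteristic formula, the right side is $\dim H^1_{\rm dR}(Z,V_\cP)$. Since $Z$ is affine, the lifts are obtained by adding to the connection a $1$-form with values in ${\rm Lie}(R_u)_\cP$. Such a form defines $m_V$ classes in each $H^1_{\rm dR}(Z,V_\cP)$, and these classes can be arbitrary. A subgroup of $G$ mapping onto $R$ is proper exactly when its image in some quotient $V\rtimes R$ is conjugate to $R$. For the Galois group, this says that a nontrivial combination of the $m_V$ classes vanishes.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{three}]
If a geometric equation has group $G$, its semisimplification has group $G/R_u$. By Deligne (1971, 4.2.9) the identity component of this group is semisimple, so $G^0$ has no nontrivial character. Conversely, if $G^0$ has no nontrivial character, apply Lemma~\ref{reductive} to $R$ and then Lemma~\ref{unipotent} with $\Sigma$ large. The irreducible factors of the resulting equation come from representations of $R$, so it is geometric.

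Let $R$ now be connected and semisimple. Choose pairwise nonconjugate homomorphisms from Proposition~\ref{blocks}.1, one for each simple factor. Their product is dense by Goursat's lemma, and it lifts to $R$ because the fundamental group is free. This proves the first assertion of Theorem~\ref{three}. In the second, if $R=1$ the given equation is already geometric. Otherwise $|\Sigma|\ge3$, and the given equation shows that (\ref{bound}) holds. Realize $R$ using three points of $\Sigma$ and apply Lemma~\ref{unipotent}.
\end{proof}

\section{Hecke Operators and the Local Systems they Produce}

From now on $H$ is a simple adjoint group and $G$ is its Langlands dual, which is simply connected. A finite group $\Gamma$ acts on $H$ and on $\PP$, freely on an affine open set $X$. Let $\B$ be a smooth moduli stack over $\Qb$ of bundles on $\PP/\Gamma$ with extra structure outside $X/\Gamma$, whose restrictions to $X/\Gamma$ amount to $\Gamma$-equivariant $H$-bundles on $X$. The two stacks we need are described in Sections 4.1 and 5.2.

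The geometric Satake equivalence gives, for each finite set $I$ and each representation $V$ of $G^I$, a Hecke functor $\T_{I,V}$ from constructible complexes on $\B$ to those on $\B\times X^I$. We write $\T_V$ when $|I|=1$. The stalk of $\T_V\cF$ at $(\cP,x)$ is the cohomology of ${\rm IC}_V\otimes\cF$ on the affine Grassmannian of modifications of $\cP$ at $\Gamma x$. We recall three properties (Mirkovi\'c and Vilonen, 2007; Yun, 2014b, Section 4; Lafforgue, 2018, Sections 1 and 12).
\begin{enumerate}
\item[(H1)] For a map $I\to J$, the pullback of $\T_{I,V}$ to $X^J$ is the Hecke functor of $V$ restricted to $G^J$. This is functorial in $V$ and compatible with composition of maps, and $\T_{\emptyset,\CC}$ is the identity.
\item[(H2)] $\T_{I\sqcup J,V\boxtimes V'}=\T_{I,V}\circ\T_{J,V'}$, compatibly with (H1).
\item[(H3)] $\T_V$ sends a simple perverse sheaf to a sum of shifted simple perverse sheaves. This is the decomposition theorem in the form of Mochizuki (2007).
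\end{enumerate}

\begin{defin}
A {\em rigid datum} consists of such a stack $\B$ together with:
\begin{enumerate}
\item a torus $S$ acting on the extra structure;
\item a finite union $\B^\circ$ of open $S$-orbits with finite stabilizers;
\item a map $f$ from one of these orbits to a torus $S'$, equivariant for a homomorphism $S\to S'$.
\end{enumerate}
Here the stabilizer of a point is its automorphism group in $\B/S$. A rank one local system $\chi$ on $S'$ is {\em admissible} if the stabilizer of each point outside $\B^\circ$ contains a $\Gm$ on which $\chi$ pulls back nontrivially. We write $\cF_\chi$ for the extension by zero of $f^*\chi$.
\end{defin}

\begin{prop}\label{hecke}
To each admissible $\chi$ is attached a conjugacy class of homomorphisms $\rho_\chi:\pi_1(X)\to G$ with reductive monodromy group, with the following properties.
\begin{enumerate}
\item For $\cP\in\B^\circ$, the cohomology sheaves of $\T_V\cF_\chi$ on $\{\cP\}\times X$ are semisimple local systems whose constituents occur in $V\circ\rho_\chi$.
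\item If $\chi$ has finite order, then $V\circ\rho_\chi$ is geometric over $\Qb$ for all $V$.
\item Suppose a symmetry of the situation preserves $\cF_\chi$, acts on $X$ by $a$ and acts on $H$ by an automorphism $\gamma$. Then $\rho_\chi\circ a_*=\nu\circ\rho_\chi$ for an automorphism $\nu$ of $G$ whose outer class corresponds to that of $\gamma$.
\item Let $\chi$ vary in a torus that has a dense open set of admissible points. On a dense open set, $\chi\mapsto[\rho_\chi]\in\Hom(\pi_1(X),G)/\!/G$ is a morphism.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the complexes on $\B$ that are equivariant for $S$ against the pullback of $\chi$. The Hecke functors preserve this condition. By admissibility such complexes have zero stalks outside $\B^\circ$. This applies to the full direct image of $f^*\chi$, so $\cF=\cF_\chi$ is a shifted simple perverse sheaf.

Since the stabilizers in $\B^\circ$ are finite, the category is semisimple with finitely many simple objects $\cF_j$ up to shift. Moreover, every equivariant complex on $\B\times X^I$ has the form $\bigoplus\cF_j\boxtimes E_j$. Thus $\T_V$ is a matrix of complexes on $X$. By (H1) and (H2), its stalk at a point of $X$ is a monoidal functor of $V$, and the specialization maps are morphisms of monoidal functors. Since representations have duals, these morphisms are invertible. So the entries of $\T_V$ have locally constant cohomology, and by (H2) the same holds for all $\T_{I,V}$.

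Fix $x_0\in X(\Qb)$ and put $\pi=\pi_1(X,x_0)$. Let $V$ be a representation of $G^I$, let $v\in V$ and $\xi\in V^*$ be invariant under the diagonal $G$, and let $(\gamma_i)\in\pi^I$. The excursion operator
\[
\cF\stackrel{v}{\longrightarrow}\T_{I,V}\cF|_{x_0}\stackrel{(\gamma_i)}{\longrightarrow}\T_{I,V}\cF|_{x_0}\stackrel{\xi}{\longrightarrow}\cF
\]
is a scalar, because $\cF$ is simple.

We now use a construction of Drinfeld (see Lafforgue and Zhu, 2018). Let $h_I(V)$ be the total cohomology of the stalk of $\T_{I,V}\cF$ at $(\cP,x_0,\dots,x_0)$, and let $\cM=h_{\{0\}}(\CC[G])$. As a $G$-module, $\CC[G]\otimes V$ is canonically the tensor product of $\CC[G]$ with the vector space $V$. Hence (H1) gives
\[
h_{\{0\}\sqcup I}(\CC[G]\boxtimes V)=\cM\otimes V.
\]
For $I=\{1\}$, the action of $\gamma\in\pi$ in position $1$ is a matrix $r_V(\gamma)$ with entries in ${\rm End}(\cM)$. For $I=\{1,2\}$, the actions in positions $1$ and $2$ on $\cM\otimes V\otimes V'$ are $r_V$ and $r_{V'}$, by (H1). They commute, and the diagonal action is $r_{V\otimes V'}$. So the entries generate a finitely generated commutative algebra $\mathcal R$, and the $r_V$ come from a homomorphism $r:\pi\to G(\mathcal R)$.

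By (H2), the element $\xi((r(\gamma_i))v)$ of $\mathcal R$ is obtained by applying $\T_{\CC[G]}$ to the excursion operator. It is therefore the same scalar. Every $G$-invariant function on $\Hom(\pi,G)$ has this form. When $\cP$ lies in the support of $\cF$ we have $\mathcal R\neq0$, so the scalars define a point of $\Hom(\pi,G)/\!/G$. We let $\rho_\chi$ represent the closed orbit over this point. The construction is canonical, which gives 3.

For any $\cP\in\B^\circ$, the $\pi$-module $h_{\{1\}}(V)$ is a direct summand of $\cM\otimes V$. An element $b\in\CC[\pi]$ acts there by a matrix over $\mathcal R$ whose characteristic polynomial is that of $b$ on $V\circ\rho_\chi$. By the Cayley--Hamilton theorem, the annihilator of $V\circ\rho_\chi$ acts nilpotently on $h_{\{1\}}(V)$. Together with (H3) this proves 1.

The trace of $V\circ\rho_\chi$ is an excursion operator for $V\boxtimes V^*$. It is thus a matrix coefficient of $h_{\{1,2\}}(V\boxtimes V^*)$, with $\pi$ acting in the first position. So each constituent of $V\circ\rho_\chi$ occurs in this local system, and (G2) gives 2.

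Finally, $h_I(V)$ is the compactly supported cohomology of a fixed complex on a fixed family, twisted by $f^*\chi$. We can form it with $\chi$ replaced by the universal local system over the coordinate ring of the parameter torus. After inverting one element of this ring, the stalks are free modules whose formation commutes with specialization. Applying this to finitely many generators of the ring of invariants gives 4.
\end{proof}

\begin{cor}\label{torsion}
In the situation of 4., suppose that $\rho_\chi$ has a monodromy group with simple identity component for all $\chi$ in a set that lies in no countable union of proper subvarieties. Then one of these groups, $M$, is up to conjugacy the monodromy group of $\rho_\chi$ for a dense set of $\chi$ of finite order.
\end{cor}

\begin{proof}
There are countably many conjugacy classes of reductive subgroups of $G$, so some $M$ occurs for a dense set of $\chi$. In characteristic zero, the tuples generating a dense subgroup of a simple group form an open set (Guralnick, 1998). Using Schreier generators, the same follows for $M$. By Proposition~\ref{hecke}.4, the $\chi$ giving $M$ therefore contain a dense constructible set, and so a dense open set. Torsion points are dense in a torus.
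\end{proof}

\section{Equivariant Local Systems from the Chevalley Involution}

Let $H$ be pinned, of type ${\rm A}_{2n-1}$, ${\rm D}_n$, ${\rm E}_6$, ${\rm E}_7$ or ${\rm E}_8$. Its Coxeter number $h$ is then even. Let $T$ be the maximal torus, $N^\pm$ the maximal unipotent subgroups and $W$ the Weyl group. We identify the roots and coroots of $H$ and $G$ by the form $(\ ,\ )$ with $(\alpha,\alpha)=2$. Simple roots $\alpha_i$ and fundamental weights $\varpi_i$ are numbered as in Bourbaki. We choose a pinned automorphism $\sigma$ and an integer $\kappa$ in one of three ways:
\begin{enumerate}
\item[(a)] $\sigma=1$ and $\kappa=1$;
\item[(b)] $\sigma\neq1$ and $\kappa=1$;
\item[(c)] $H$ has type ${\rm D}_4$, $\sigma$ has order $3$ and $\kappa=3$.
\end{enumerate}
In case (c) let $\tau$ be the pinned involution fixing node $1$, and otherwise let $\tau=1$. Let $\theta$ be the product of $\tau$ and the Chevalley involution.

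The group $\Gamma$, of order $2\kappa$, is generated by $\iota:t\mapsto1/t$, acting on $H$ by $\theta$, and in case (c) by $t\mapsto e^{2\pi i/3}t$, acting by $\sigma$. It acts freely on $X=\{t\in\Gm:t^{2\kappa}\ne1\}$. Let $\Gamma_0$ be the stabilizer of $0$. Then $S=T^{\Gamma_0}$ is a torus, on which $\theta$ acts by inversion.

Let $\hat T$ be the maximal torus of $G$ and $\hat S=\hat T^\sigma$. A bar denotes restriction to $\hat S$. The restricted roots form a root system $\overline\Phi$ with Weyl group $W^\sigma$, whose weight lattice is the character group of $\hat S$. In case (b) its type is ${\rm C}_n$, ${\rm B}_{n-1}$, ${\rm F}_4$ or ${\rm G}_2$.

Our parameter is a $\sigma$-invariant complex weight $s=\sum s_i\varpi_i$. It is {\em generic} if the $s_i$, one for each $\sigma$-orbit, are algebraically independent over $\QQ$. We shall attach to it a homomorphism $\rho_s:\pi_1(X)\to G$ and prove the following.

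\begin{prop}\label{mono}
Let $M$ be the monodromy group of $\rho_s$ for generic $s$. In cases {\rm (a)} and {\rm (c)}, $M=G$. In case {\rm (b)}, $M^0$ is the simply connected group with root system $\overline\Phi$.
\end{prop}

\subsection{The Rigid Datum}

Let $\B$ classify $\Gamma$-equivariant $H$-bundles $\cP$ on $\PP$ with a point $e$ of $\cP_0^{\Gamma_0}/(N^+)^{\Gamma_0}$. Then $e$ is a reduction to $N^+$ at $0$, and $\iota e$ is a reduction to $N^-$ at $\infty$. The torus $S$ acts on $e$. Let $\B^\circ$ be the open substack where the underlying bundle is trivial and these two reductions are opposite. On $\B^\circ$ write $e=g_1N^+$ and $\iota e=g_2N^-$ in any trivialization, and define $f\in T$ by $g_2^{-1}g_1\in N^-fN^+$.

\begin{lem}\label{datum}
$\B^\circ$ is a single $S$-orbit with finite stabilizer. The map $f$ has values in $S$ and is equivariant for the squaring map of $S$. The stabilizer of any other point contains a $\Gm$ that maps to $S$ by a coroot of $H^{\Gamma_0}$.
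\end{lem}

\begin{proof}
Let $\cA$ be the group of automorphisms of $\cP$, not necessarily equivariant, that preserve the Borel reductions at $0$ and $\infty$. By the Birkhoff decomposition, $\cA$ is connected and solvable. Moreover, evaluation at $0$ and at $\infty$ gives two isomorphisms from a maximal torus of $\cA$ to $T$, which differ by some $w\in W$.

The finite group $\Gamma$ acts on $\cA$ and so preserves a maximal torus. Identify this torus with $T$ by evaluation at $0$. Then $\Gamma_0$ acts in the given way and commutes with $w$, and $\iota$ acts by $\theta w$. On the cocharacters of $S$, therefore, $\iota$ acts by $-w$, and $w^2=1$ in the Weyl group of $H^{\Gamma_0}$. If $w\ne1$, then $w$ sends some coroot to its negative. That coroot is a one-parameter group of equivariant automorphisms, as required.

If $w=1$, the torus defines an equivariant reduction of $\cP$ to $T$, compatible with both Borel reductions. Its degree is a $\Gamma$-invariant cocharacter, so it is zero and the point lies in $\B^\circ$. Conversely, $w=1$ on $\B^\circ$. The equivariant structure is then a cocycle $\Gamma\to T$, which the existence of $e$ lets us take trivial on $\Gamma_0$. Its value at $\iota$ lies in $S$, and is a coboundary because squaring is surjective on $S$. So $\cP$ is the standard equivariant bundle, $e\in S$ is defined up to elements of order two, and $f=e^2$.
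\end{proof}

We thus have a rigid datum with $S'=S$. Let $\chi_s$ be the local system for which $f^*\chi_s$ is spanned by the branches of $f^s$. It is admissible when $2(s,\mu)\notin\ZZ$ for all coroots $\mu$ of $H^{\Gamma_0}$. We put $\rho_s=\rho_{\chi_s}$. Proposition~\ref{hecke}.3 applies to three kinds of symmetry: the elements of $\Gamma$; the map $t\mapsto-t$, acting trivially on $H$; and, in case (b), $\sigma$ acting trivially on $X$.

\subsection{A Period Integral}

Call a node $o$ {\em usable} if $\lambda=\varpi_o$ is minuscule or is the highest root; in case (c) we allow only $o=1$. Fix such a node, and let $V$ be the representation of $G$ with highest weight $\lambda$. Let $Y$ be the Schubert variety of $\lambda$, blown up at its one singular point when $\lambda$ is the highest root. It is smooth and projective, of some dimension $d$. Write $t^\lambda\in Y$ for the $T$-fixed point given by $\lambda$.

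A point $(z,x)\in Y\times X$ defines a modification of the standard bundle at $\Gamma x$. Let $U\subset Y\times X$ be the open set where this modification lies in $\B^\circ$, so that $f$ is defined on $U$. We give $H$ and $Y$ the real structure obtained by composing the split one with $\tau$. For a node $i$, let $K_i\subset H^\Gamma(\RR)$ be the rotation group of the root subgroup ${\rm SL}_2$ of $\alpha_i$, embedded diagonally over the $\Gamma_0$-orbit of $i$.

Suppose $0<x<1$ and $z\in Y(\RR)$. The modified bundle is invariant under $t\mapsto1/\bar t$ combined with the compact conjugation of $H$. Trivialize it over the closed unit disc. By the Iwasawa decomposition of the loop group (Pressley and Segal, 1986, Chapter 8), the trivialization can be made unitary on the circle, and it then extends to $\PP$ by reflection. Comparing it with the standard trivialization gives a rational map $u:\PP\to H$, unitary on $|t|=1$, with $u(\infty)^{-1}=u(0)^*$. Hence $(z,x)\in U$, and
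\begin{equation}\label{norm}
f(z)^\psi=\|u(0)v_\psi\|^2
\end{equation}
for each dominant weight $\psi$, where $v_\psi$ is a unit highest weight vector. An element $k\in K_i$ acts by replacing $u$ with $uk^{-1}$.

\begin{lem}\label{form}
There is a relative $d$-form $\omega$ on $U$, defined over $\Qb$, that for $0<x<1$ is a nonnegative $K_i$-invariant density on $Y(\RR)$, suitably oriented, and does not vanish at $t^\lambda$.
\end{lem}

\begin{proof}
The modified bundles have degree zero. Let $\Theta_x$ be the pullback to the open Schubert cell of the divisor of nontrivial bundles. It does not contain $t^\lambda$. If the modification varies at one point only, the divisor of nontrivial bundles is the complement of the big cell, which has level one. So $\Theta_x$ has level $|\Gamma|=2\kappa$. The anticanonical bundle has level $h$, since $\sum_{\alpha>0}(\alpha,\lambda)\alpha=h\lambda$. The Picard group of the open cell is $\ZZ$, and $2\kappa$ divides $h$. There is therefore a unique form $\omega$ with divisor $-(h/2\kappa)\Theta_x$ and a fixed nonzero real value at $t^\lambda$.

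By uniqueness, $\omega$ is real for real $x$ and is invariant under the compact connected groups $K_i$. In the singular case, the Schubert variety near its singular point is the closure of the minimal nilpotent orbit. There $\omega$ is a unit times the Liouville form, which is homogeneous of degree $h-1$. So $\omega$ vanishes on the exceptional divisor to the even order $h-2$, and it orients $Y(\RR)$.
\end{proof}

We study the period
\[
\beta(x;s)=\int_{Y(\RR)}f^s\,\omega .
\]
Moving the compact cycle continues it to the universal cover of a small punctured disc about $x=0$, where it is entire in $s$. For $P\ge Q\ge0$ put
\[
k_a(P,Q)=\frac1{2\pi}\int_0^{2\pi}(P^2\cos^2\vartheta+Q^2\sin^2\vartheta)^a\,d\vartheta .
\]
We use the classical identity $k_a=(PQ)^{2a+1}k_{-1-a}$ for $Q>0$. We also use that the beta integral $c(a)=k_a(1,0)$ is meromorphic, with poles at $a=-\frac12-n$ for $n\ge0$.

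\begin{lem}\label{weyl}
There is a rational weight $\delta$ with $\beta(x;w(s+\delta)-\delta)=\beta(x;s)$ for all $w\in W^\sigma$.
\end{lem}

\begin{proof}
Let $i$ be a node fixed by $\tau$, and let $\kappa_i$ be the size of its $\Gamma_0$-orbit. Let $\Pi_i$ be the plane spanned by the vectors of weights $\varpi_i$ and $\varpi_i-\alpha_i$ in the $i$th fundamental representation. The group $K_i$ rotates $\Pi_i$, and it fixes $v_{\varpi_j}$ for $j$ outside the $\Gamma_0$-orbit of $i$. The Hermitian form $\|u(0)v\|^2$ is real on $\Pi_i$, because $z$ is real.

By (\ref{norm}), averaging over $K_i$ replaces the factor $f^{a\varpi_i}$ of $f^s$, where $a=\kappa_is_i$, by $k_a(P,Q)$. Here $P$ and $Q$ are the singular values of $u(0)$ on $\Pi_i$. Now $\wedge^2\Pi_i$ is a highest weight line of weight $2\varpi_i-\alpha_i$, so $(PQ)^2=f^{2\varpi_i-\alpha_i}$. The identity for $k_a$ gives the assertion for the simple reflections of $H^{\Gamma_0}$, with $\delta=\sum\varpi_i/2\kappa_i$. When $\kappa=1$ the argument applies to all weights $s$ and all of $W$, which covers case (b).
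\end{proof}

Let $O$ be the $\sigma$-orbit of $o$. Put $a=\kappa s_o$, and for a restricted weight $\mu$ put $e_\mu=-2\kappa(s,\mu)$.

\begin{lem}\label{asymp}
There are $e\in\QQ$, integers $k,m_0\ge0$ and a sequence of positive $x$ tending to $0$ with the following property. On the convex domain
\[
\mathcal D=\{s:\ {\rm Re}\,s_j>m_0+3\max(0,-{\rm Re}\,a)\mbox{ for all }j\notin O\}
\]
there is a holomorphic function $C(s)$, positive at real points, such that along the sequence
\[
x^{-e_{\bar\lambda}-e}\,|\log x|^{-k}\,\beta(x;s)\longrightarrow c(a)\,C(s)
\]
for every real $s\in\mathcal D$ with $a>0$.
\end{lem}

\begin{proof}
The modifications in the unit disc lie at $e^{2\pi ij/\kappa}x$ and have types $\sigma^j\lambda$, for $0\le j<\kappa$. Let $b_j(t)$ be the Blaschke factors vanishing at these points, and let $\Lambda=\sum_j\sigma^j\lambda$. In the $i$th fundamental representation,
\[
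u_i(t)=\prod_jb_j(t)^{(\varpi_i,\sigma^j\lambda)}\,u(t)
\]
is holomorphic on the disc and unitary on the circle. It is therefore a contraction. Put $F_i=\|u_i(0)v_{\varpi_i}\|^2$. Then $0<F_i\le1$, all $F_i$ equal $1$ at $t^\lambda$, and $f^s=x^{e_{\bar\lambda}}\prod F_i^{s_i}$. In case (c) we have $F_1=F_3=F_4$. Put $\Delta=\prod_{j\notin O}F_j$.

Let $P_i\ge Q_i$ be the singular values of $u_i(0)$ on $\Pi_i$. As in the last proof,
\[
Q_i^2\le F_i\le P_i^2\le1,\qquad(P_iQ_i)^2=x^{2(\alpha_i,\Lambda)}\prod_{j\ {\rm adjacent\ to}\ i}F_j .
\]
For $i=o$ we have $(\alpha_o,\Lambda)=1$, and the same calculation shows that $\wedge^2u_o(t)$ is divisible by $b_0(t)$ on $\wedge^2\Pi_o$. So $u_o(x)$ kills a unit vector of $\Pi_o$, and Schwarz's lemma gives $Q_o\le x$. No two nodes of $O$ are adjacent, so $P_o^2\ge\Delta$. In case (b), the other nodes $i\in O$ have $(\alpha_i,\Lambda)=0$, and so $F_i\ge(P_iQ_i)^2\ge\Delta$.

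Let $\Xi$ be $P_o^2$, multiplied in case (b) by these other $F_i$. Then $\Delta^3\le\Xi\le1$, and averaging over $K_o$ gives
\begin{equation}\label{average}
x^{-e_{\bar\lambda}}\beta(x;s)=\int_{Y(\RR)}\prod_{j\notin O}F_j^{s_j}\,(\Xi/P_o^2)^a\,k_a(P_o,Q_o)\,\omega .
\end{equation}
For $a>0$, the difference between $(\Xi/P_o^2)^ak_a(P_o,Q_o)$ and $c(a)\Xi^a$ tends to $0$ uniformly as $x\to0$, because $Q_o\le x$.

Let $m$ run over the positive multiples of the order of the center of $G$, and put $I_m(x)=\int\Delta^m\omega$. These are periods of the one family $U\to X$ with constant coefficients. By the monodromy theorem, $I_m\sim c_mx^{\epsilon_m}|\log x|^{k_m}$, where $c_m>0$ and the $\epsilon_m$ are rational with bounded denominators. The functions involved are semialgebraic in $(z,x)$. So for small $x$ the neighborhood $\{\Delta\ge\frac12\}$ of $t^\lambda$ has measure at least a fixed power of $x$, and the $\epsilon_m$ are bounded above. Since $I_m$ decreases with $m$, the pair $(\epsilon_m,k_m)$ has a constant value $(e,k)$ for $m\ge m_0$, say.

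Push the probability measures $\Delta^{m_0}\omega/I_{m_0}$ forward to a compact cube by $((F_j)_{j\notin O},\Xi)$. Choose a sequence $x\to0$ along which they converge weakly, to $\mu_0$ say. For $m>m_0$ the integral of $\Delta^{m-m_0}$ against $\mu_0$ is $c_m/c_{m_0}>0$, so $\{\Delta>0\}$ has positive mass. By (\ref{average}) the lemma holds with
\[
C(s)=c_{m_0}\int_{\Delta>0}\prod_{j\notin O}F_j^{s_j-m_0}\,\Xi^a\,d\mu_0 .
\]
This is holomorphic on $\mathcal D$ because $\Delta^3\le\Xi\le1$.
\end{proof}

\subsection{The Differential Equation at $\boldsymbol{x=0}$}

Treat the $s_i$ as indeterminates, and let $L\in\Qb(s)(x)[d/dx]$ be the minimal operator of the class of $f^s\omega$ in the twisted de Rham cohomology of $U\to X$. For generic $s$ it is regular singular, and its solution space $\Sol$ consists of the periods of $f^s\omega$ (Deligne, 1970). Thus $\beta\in\Sol$, and by Poincar\'e duality $\Sol$ is a quotient of the local system $H^d_c(U_x,f^*\chi_s)$.

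The direct image of the constant sheaf of $Y$ on the Schubert variety is ${\rm IC}_V$ up to shift, together with skyscraper sheaves at the singular point, where $f=1$. By Proposition~\ref{hecke}.1, $\Sol$ is therefore a representation of $M$. It is a sum of constituents of $V$ and, when $\lambda$ is the highest root, of trivial representations.

Let $g_0\in M$ be the local monodromy of $\rho_s$ at $0$. In cases (b) and (c), Proposition~\ref{hecke}.3 gives an automorphism $\nu$ of $G$, of outer class $\sigma^{\pm1}$, that normalizes $M$ and fixes $g_0$. In case (b) it centralizes $M$. In case (c) it describes the effect of the rotation about $0$, with base points joined by a circular arc.

\begin{lem}\label{local}
Let $s$ be generic. After conjugating $\rho_s$, and in case {\rm (a)} composing it with an automorphism of $G$ that preserves $V$, we have $g_0^m=\exp(-4\pi i\kappa ms)$ for some $m>0$. In particular $\hat S\subset M^0$.
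\end{lem}

\begin{proof}
In cases (b) and (c), use for this proof a minuscule node moved by $\sigma$. In all cases the nonzero restricted weights of $V$ then form one orbit $\Omega=W^\sigma\bar\lambda$.

For real generic $s$ the exponents of $L$ at $0$ are real, by the monodromy theorem for unitary coefficients. So Lemmas \ref{weyl} and \ref{asymp} show that for each $\mu\in\Omega$ some element of $e_\mu+\QQ$ is an exponent, for some generic $s$. The indicial polynomial is defined over $\Qb(s)$, so this holds for all generic $s$. Thus each $\exp(2\pi ie_\mu)$ is, up to a root of unity, an eigenvalue of $g_0$ on $V$.

Let $T_0$ be the identity component of the closed group generated by the semisimple part of $g_0$. We claim that $T_0$ is conjugate to a subtorus of $\hat S$. This is clear in case (a). Otherwise $\nu$ fixes $T_0$, and so preserves the parabolic subgroup of a general cocharacter of $T_0$. After adjusting $\nu$ by an element of the centralizer of $T_0$, it preserves a Borel subgroup and a maximal torus containing $T_0$. It acts on that torus by $\sigma^{\pm1}$, which proves the claim.

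The numbers $\exp(2\pi ie_\mu)$ generate a group of rank $\dim\hat S$. Hence $T_0=\hat S$. Moreover, there is a linear automorphism $\varphi$ of the space of restricted weights, with $\varphi(\Omega)=\Omega$, such that $g_0$ has eigenvalue $\exp(2\pi ie_\mu)$ in weight $\varphi(\mu)$, up to roots of unity. By inspection, a linear symmetry of $\Omega$ is an automorphism of $\overline\Phi$, and it lies in $W^\sigma$ in cases (b) and (c). So we may take $\varphi=1$. Finally, $g_0$ is semisimple because the centralizer of $\hat S$ is $\hat T$.
\end{proof}

It follows that $\Sol$ is the sum of its $\hat S$-weight spaces $\Sol_\mu$. The space $\Sol_\mu$ has a basis of solutions $x^{e_\mu}\phi(x)$ with $\phi\in\Qb(s)((x^{1/m}))$. Write $\beta=\sum\beta_\mu$ accordingly. Each $\beta_\mu$ is obtained from $\beta$ by applying an interpolation polynomial in the $m$th power of the local monodromy, so it is meromorphic in $s$.

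Call $(\mu,\mu')=(w\bar\lambda,\,w(\bar\lambda-\bar\alpha_o))$, with $w\in W^\sigma$, an {\em edge}. The next lemma shows that differential operators cannot separate the two ends of an edge.

\begin{lem}\label{key}
Let $(\mu,\mu')$ be an edge, let $\eta\in\QQ$, and let $\R y(x)=y(e^{2\pi i\eta}x)$. Suppose that, for one generic $s$, there are $\varepsilon,\varepsilon'\in\Qb$ and a differential operator $D$, with coefficients rational on a finite unramified cover of $X$, such that $D\R$ acts on $\Sol_\mu$ and $\Sol_{\mu'}$ by the scalars
\[
\xi=\varepsilon\exp(2\pi i\eta e_\mu)\quad\mbox{and}\quad\xi'=\varepsilon'\exp(2\pi i\eta e_{\mu'}).
\]
Then there is $b\in\QQ$ with $\varepsilon\exp(2\pi i\eta(2n+b))=\varepsilon'$ for all large integers $n$.
\end{lem}

\begin{proof}
First let $w=1$. Comparing leading terms in Lemma~\ref{asymp}, the coefficient of $x^{e_\mu+e}$ in $\beta_\mu$ is $c(a)C(s)$ for real generic $s\in\mathcal D$ with $a>0$. By analytic continuation this holds on all of $\mathcal D$. Each hyperplane $a=-\frac12-n$ contains real points of $\mathcal D$, where $C(s)>0$. So $\beta_\mu$ has a pole along each of these hyperplanes, on which $e_\mu-e_{\mu'}=2n+1$. By Lemma~\ref{weyl}, for any edge there is $b\in\QQ$ such that $\beta_\mu$ has a pole along every hyperplane
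\[
H_n:\quad e_\mu-e_{\mu'}=2n+b,\qquad n\ge0 .
\]
No third restricted weight of $V$ lies on the line through $\mu$ and $\mu'$. At a general point of $H_n$, the monodromy eigenvalues for $\mu$ and $\mu'$ are therefore distinct from all the others. So the interpolation polynomial giving $\beta_\mu+\beta_{\mu'}$ is holomorphic there, and this sum has no pole along $H_n$.

The cover in the hypothesis is defined over $\Qb$. Write $D=q^{-1}D_1$, where $q\ne0$ and the coefficients of $D_1$ are regular functions on it. The hypothesis says that
\[
D_1\big(x^{e_\mu}\phi(e^{2\pi i\eta}x)\big)=\varepsilon\,q\,x^{e_\mu}\phi(x)
\]
for the basis solutions in $\Sol_\mu$, and similarly for $\mu'$. These are homogeneous linear conditions on $(q,D_1)$, defined over $\Qb(s)$. They therefore have a solution with $q\neq0$ that is polynomial in $s$ over $\Qb$. For this solution we get
\[
q\,(\xi-\xi')\,\beta_\mu=(D_1\R-q\xi')(\beta_\mu+\beta_{\mu'})
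\]
for all generic $s$, and so identically. The right side has no pole along $H_n$, and $q$ vanishes on only finitely many $H_n$. Hence $\xi=\xi'$ on $H_n$ for large $n$.
\end{proof}

The operators $D$ will come from the following observation. Suppose a linear map between the solution spaces of two regular singular operators commutes with a subgroup of finite index in $\pi_1(X)$. By Cramer's rule it is then given by a differential operator with coefficients rational on the corresponding cover.

\subsection{Proof of Proposition \ref{mono}}

Let $(\mu,\mu')$ be an edge. The weight $\mu$ has multiplicity one in $V$. Let $V'$ be the irreducible $M^0$-submodule of $V$ containing it. If $\mu'$ were not a weight of $V'$, the projection of $\Sol$ onto its $V'$-isotypic part would contradict Lemma~\ref{key}, with $\eta=0$, $\varepsilon=1$ and $\varepsilon'=0$. So $\mu'$ is a weight of $V'$.

For the ordering given by the chamber of $w$, the weight $\mu$ is highest and $\mu-\mu'=w\bar\alpha_o$ is simple. This difference is a sum of positive $\hat S$-weights of ${\rm Lie}(M)$, so it is one such weight. We have shown that all roots in $W^\sigma\bar\alpha_o$ are $\hat S$-weights of ${\rm Lie}(M)$.

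\medskip
\noindent{\bf Case (a).} The group $M$ contains $\hat T$ and has all the roots, so $M=G$.

\medskip
\noindent{\bf Case (b).} The automorphism $\nu$ centralizes $M$ and acts on $\hat T$ by $\sigma^{\pm1}$. So $\hat S$ is a maximal torus of $M^0$. There is a usable node moved by $\sigma$ and a usable node fixed by $\sigma$. We may take $1$ and $n$ for ${\rm A}_{2n-1}$, $n$ and $1$ for ${\rm D}_n$, and $1$ and $2$ for ${\rm E}_6$ and for triality. These give the short and the long roots of $\overline\Phi$. Thus $M^0$ has root system $\overline\Phi$. It is simply connected because the character group of $\hat S$ is the weight lattice.

\medskip
\noindent{\bf Case (c).} The maximal torus $(M\cap\hat T)^0$ of $M^0$ contains $\hat S$ and is stable under $\sigma$, so it is $\hat T$ or $\hat S$. If it is $\hat T$, the roots of $M^0$ form a $\sigma$-stable set meeting every fiber over a short root of $\overline\Phi$. They then include all $18$ roots moved by $\sigma$. These generate ${\rm D}_4$, so $M=G$.

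Suppose it is $\hat S$. Since $\nu$ fixes $\hat S$, it acts on $M^0$ as conjugation by some $g\in\hat S$. Take $\eta=\frac13$. Replacing $g$ by its inverse if necessary, the continuation of $\R y$ along $\gamma\in\rho_s^{-1}(M^0)$ is $\R(g^{-1}\rho_s(\gamma)g\,y)$, for all $y\in\Sol$. The map $\R y\mapsto gy$ therefore commutes with these $\gamma$, and is given by a differential operator.

Since $\R^3=g_0$ on $\Sol$, the element $g_0g^{-3}$ commutes with $M^0$ on $\Sol$. Its $m$th power lies in $\hat S$ and is a scalar on $V'$. So $\mu(g)/\mu'(g)$ equals $\exp(2\pi i(e_\mu-e_{\mu'})/3)$ up to a root of unity. After scaling the operator, Lemma~\ref{key} applies with $\varepsilon=1$ and $\varepsilon'$ a root of unity. It says that $\exp(4\pi in/3)$ is eventually constant, which is false. \qed

\begin{ex}
Let $H$ have type ${\rm E}_6$ or ${\rm E}_7$, in case (a), with $\lambda$ minuscule. The maximal compact subgroup $K$ of the split real form is transitive on $Y(\RR)$, and $u(t)=\lambda(b_0(t))^{-1}k$. Up to a constant,
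\[
\beta(x;s)=\int_K\prod_i\|\lambda(x)^{-1}k\,v_{\varpi_i}\|^{2s_i}\,dk .
\]
This is the zonal spherical function restricted to the ray of $\lambda$. By Proposition~\ref{mono}, for generic $s$ its differential equation has as Galois group the simply connected group ${\rm E}_6$ or ${\rm E}_7$.
\end{ex}

\subsection{Proof of Proposition \ref{blocks} in Most Cases}

By Corollary~\ref{torsion} and Proposition~\ref{hecke}.2, a dense set of $\chi$ of finite order gives homomorphisms $\rho_\chi$ that are geometric in every representation and have a fixed monodromy group $M$ as in Proposition~\ref{mono}. Put $\g={\rm Lie}(M)$. The group $M^0$ is simply connected, and each of its irreducible representations occurs in a representation of $G$. So the induced homomorphisms $\bar\rho_\chi:\pi_1(X)\to\Int(\g)$ are strongly geometric, with dense image. By Lemma~\ref{local} the class of the local monodromy at $0$ is a nonconstant function of $\chi$. Since $M\to\Aut(\g)$ has finite kernel, the $\bar\rho_\chi$ fall into infinitely many $\Aut(\g)$-classes.

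The image of $\bar\rho_\chi$ has trivial centralizer in $\Aut(\g)$. Suppose a finite group acts freely on $X$ and preserves $\bar\rho_\chi$ up to $\Aut(\g)$. Then $\bar\rho_\chi$ extends uniquely to the fundamental group of the quotient.

For $\kappa=1$, apply this to $t\mapsto-t$. The quotient is $\PP-\{0,1,\infty\}$, and the extension has values in $\Int(\g)$. This proves part 1 for every type except ${\rm A}_{2n}$. It also proves part 2 when $\Out(\g)$ is trivial.

Next apply it to $\Gamma$. In case (a), the Chevalley involution generates $\Out(\g)$ for ${\rm E}_6$ and for ${\rm A}_{2n-1}$ with $n\ge2$. In case (c), $\Gamma$ maps isomorphically to the outer automorphism group of ${\rm D}_4$. This proves part 2 for these types.

\section{A Hypergeometric Construction for the Types $\boldsymbol{{\rm A}_{2n}}$ and $\boldsymbol{{\rm D}_n}$}

It remains to prove both parts of Proposition~\ref{blocks} for ${\rm A}_{2n}$, and part 2 for ${\rm D}_n$ with $n\ge5$. We work on the line with coordinate $w$ and use the following facts from Beukers and Heckman (1989). Given two lists of $m$ nonzero numbers, with no member of one inverse to a member of the other, there is a unique irreducible local system on $\PP-\{0,1,\infty\}$ that has these eigenvalues at $0$ and $\infty$ and a pseudoreflection at $1$. At $0$ it has one Jordan block for each eigenvalue. When the eigenvalues are roots of unity it is geometric, by Euler's integral.

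\subsection{Proof for $\boldsymbol{{\rm A}_{2n}}$}

Let $m=2n+1$ and let $c\neq\pm1$ be a root of unity. Let $\cH$ have eigenvalues $(1,\dots,1,c)$ at $0$ and $(-1,\dots,-1,-1/c)$ at $\infty$. The identity component of its monodromy group contains a unipotent element with blocks of sizes $2n$ and $1$. By Clifford's theorem this component is irreducible. An irreducible connected subgroup of ${\rm SL}_m$ normalized by a pseudoreflection is ${\rm SL}_m$, ${\rm SO}_m$ or ${\rm Sp}_m$ ({\it loc.\ cit.}, Proposition 6.4). The block sizes exclude the last two.

We thus obtain dense, strongly geometric homomorphisms into ${\rm PGL}_m$, in infinitely many classes as $c$ varies. By uniqueness, the pullback of $\cH$ under $w\mapsto1/w$ is the dual of $\cH$ twisted by $\sqrt w$. The extension argument of Section 4.5 now gives part 2.

\subsection{Proof for $\boldsymbol{{\rm D}_n}$}

Let $m=2n$. For parameters $a_1,\dots,a_{m-1}$, let $\cH_a$ have eigenvalues
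\[
1,\ -1,\ e^{\pm2\pi ia_k}\ (k\mbox{ even})\ \mbox{ at }0,\qquad e^{\pm2\pi ia_k}\ (k\mbox{ odd})\ \mbox{ at }\infty .
\]
For very general $a$ its monodromy group is ${\rm O}_m$ ({\it loc.\ cit.}, Theorems 5.3, 5.8 and 6.5). As in Corollary~\ref{torsion}, the same then holds on a dense open set of the torus of eigenvalues. The determinant defines a rational double cover $X$ of $\PP-\{0,1,\infty\}$, branched at $0$ and $1$. Since $\Aut(\g)={\rm PO}_m$, it suffices to show that the projective monodromy is strongly geometric for a dense set of torsion parameters. The difficulty lies in the spin representations. We use a second rigid datum, a tame analogue of those of Kamgarpour, Xu and Yi (2023).

Consider vector bundles $\cE$ of rank $m$ on the $w$-line with a symmetric form, valued in a line bundle, whose discriminant has simple zeros at $0$ and $1$ and no others. Equip them with complete self-dual chains of lattices through $\cE$ at $0$ and $\infty$, and take them up to twisting by line bundles. The chains assign to a rational section an {\em order} at $0$ and a {\em degree} at $\infty$, both raised by $m$ under multiplication by $w$. We index them so that, modulo $m$, the form pairs the graded lines $i$ and $-i$ at $0$, and the graded lines $j$ and $-1-j$ at $\infty$.

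The flag at $\infty$ identifies the discriminant cover with $X$. So over $X$ these objects are equivariant bundles for $H={\rm PSO}_m$, and $G={\rm Spin}_m$. Let $\B$ classify them together with generators of the graded lines at $0$ and at $\infty$, each set taken up to a common scalar. The torus $S=S'\times S'$ acts, where $S'=\Gm^m/\Gm$. We map $S$ to $S'$ by the ratio of its two factors.

By the Birkhoff decomposition, $\cE$ is a sum of line bundles compatible with both chains. Equivalently, there are basis sections $v_i$ over $\Gm$ of order $i$ and degree $b(i)$, with $v_{i+m}=wv_i$, for a permutation $b$ of $\ZZ$. Let $\B^\circ$ be the open substack where $b$ is a translation.

\begin{lem}
$\B^\circ$ is a finite union of open $S$-orbits with finite stabilizers. The stabilizer of any other point contains a $\Gm$ that maps to $S'$ by one of finitely many nonzero cocharacters.
\end{lem}

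\begin{proof}
Let $\cA$ be the algebra of endomorphisms of $\cE$ that preserve the two chains and the radical line at $w=1$. The form gives an involution of $\cA$.

Suppose $b$ is a translation. There are finitely many such $b$ up to twisting, and there are no maps between distinct summands that respect the chains. Comparing orders and degrees, the form pairs each $v_i$ with exactly two consecutive $v_j$ modulo $m$. Both coefficients are nonzero, since the pairings of graded lines at $0$ and $\infty$ are perfect. So all coordinates of the radical line are nonzero. The bundle with its chains and its line is therefore unique, and $\cA=\CC$. The form is then unique up to a scalar. This proves the first assertion.

Otherwise there are $i<j$ with $b(i)>b(j)$. Then $v_i\mapsto v_j$ is a map between distinct summands that respects the chains and does not vanish at $1$. Using it, we can make a coordinate of the radical line vanish. So $\cA$ contains an idempotent of rank one.

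The algebra $\cA$ acts on the graded lines at $\infty$ by characters, whose common kernel is its radical. The involution exchanges the characters of lines $j$ and $-1-j$, and these lines are distinct because $m$ is even. It therefore moves our idempotent modulo the radical. Choosing a maximal torus of $\cA^\times$ stable under the involution, we get a nontrivial $\Gm$ of isometries.

Its weights $\epsilon_i$ at $0$ and $\epsilon'_j$ at $\infty$ lie in $\{0,\pm1\}$, with $\epsilon_{-i}=-\epsilon_i$ and $\epsilon'_{-1-j}=-\epsilon'_j$. If its image in $S'$ were trivial, then $\epsilon=\epsilon'$, since both have sum zero. This gives $\epsilon_{-i}=\epsilon_{-1-i}$ for all $i$, and so $\epsilon=0$, a contradiction.
\end{proof}

On the orbit where $b(i)=i$, let $f=(f_i)\in S'$, where $f_i$ is the ratio of the leading coefficients of $v_i$ at $\infty$ and at $0$. This is a rigid datum, and the admissible $\chi$ contain a dense open set.

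\begin{lem}
Let $V$ be the standard representation of ${\rm Spin}_m$. There is an isogeny $\chi\mapsto(e^{2\pi ia_k})$ such that $V\circ\rho_\chi\simeq\cH_a|_X$ whenever $\chi$ is admissible and $\cH_a$ has monodromy group ${\rm O}_m$.
\end{lem}

\begin{proof}
As base point take the module $\CC[y,y^{-1}]$ over $\CC[w,w^{-1}]$, where $y^m=w$, with order and degree in $y$. The form $\langle v,v'\rangle$ is the sum of those terms of $vv'(1-y)$ whose exponents are divisible by $m$. The Schubert variety of $V$ is the quadric of isotropic lines $\CC\ell$ in the fiber at $w=x$. If $\tilde\ell$ lifts $\ell$, then $\tilde\ell/(w-x)$ is a local section of the modified bundle exactly when $\langle\tilde\ell,\tilde\ell\rangle$ vanishes to second order at $x$.

Let $\ell_i=\sum_{k=i}^{i+m-1}c_ky^k$ be the lift with the indicated exponents, so that $c_{k+m}=c_k/x$. Let $q_i$ be the value of $w\frac d{dw}\langle\ell_i,\ell_i\rangle$ at $x$; it depends only on $i$ modulo $m$. A section of order at least $i$ and degree less than $i$ must be a multiple of $\ell_i/(w-x)$. So the modification lies in $\B^\circ$ exactly on the set $U$ where all $q_i\ne0$. On a dense part of $U$ we have $v_i=(q_{i+1}\ell_i-q_i\ell_{i+1})/(w-x)$, which gives $f_i=q_i/q_{i+1}$.

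From $\ell_{i+1}=\ell_i+c_iy^i(w/x-1)$ and $\langle\ell_0,\ell_0\rangle=c_0^2(1-w/x)$ we get
\[
q_0=-c_0^2,\qquad q_{i+1}-q_i=2c_i(c_{-i}-c_{-i-1}).
\]
Rename $q_0,q_1,q_{-1},q_2,\dots,q_n$ as $p_1,\dots,p_m$, and $c_0,c_{-1},c_1,c_{-2},\dots,c_{-n}$ as $z_1,\dots,z_m$. By induction the relations become
\begin{equation}\label{chain}
p_1=-z_1^2,\qquad p_k+p_{k+1}=-2z_kz_{k+1}\quad(1\le k<m),\qquad p_m=-z_m^2/x .
\end{equation}
The compatibility of these $m+1$ equations is the equation of the quadric.

On a stratum of $U$ where some $z_k=0$, we can multiply the later $z_j$ alternately by $x^{\pm1/2}$ and remove $x$ from (\ref{chain}) without changing $f$. Such strata contribute only constituents of rank one to the cohomology.

On the remaining open set put $r_k=p_{k+1}/p_k$ and $J(r)=(1+r)^2/4r$. Then $J(r_k)=z_k^2z_{k+1}^2/p_kp_{k+1}$, and (\ref{chain}) identifies this set with
\[
\Big\{r\in(\Gm-\{-1\})^{m-1}:\ \prod_kJ(r_k)^{(-1)^{k-1}}=x\Big\}.
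\]
Here $f^*\chi$ is the local system of $\prod r_k^{a_k}$, and this defines the isogeny. The compactly supported cohomology is thus the multiplicative convolution of the sheaves $J_*(r^{a_k})$ for $k$ odd with the pullbacks of these sheaves under $w\mapsto1/w$ for $k$ even.

The sheaf $J_*(r^{a})$ is hypergeometric of rank two, with eigenvalues $1,-1$ at $0$ and $e^{\pm2\pi ia}$ at $\infty$. Up to Kummer constituents, convolution of hypergeometric sheaves concatenates the lists of eigenvalues and cancels each eigenvalue at $0$ against an inverse one at $\infty$ (Loeser and Sabbah, 1991; compare Katz, 1990, 8.4). Here $n-1$ of the $n$ pairs $1,-1$ at $0$ cancel, and what remains is $\cH_a$.

So the irreducible local system $\cH_a|_X$ occurs in the cohomology of $\T_V\cF_\chi$ at the base point. By Proposition~\ref{hecke}.1 it occurs in $V\circ\rho_\chi$, and both have rank $m$.
\end{proof}

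Take $\chi$ of finite order in the dense open set where this lemma applies. By Proposition~\ref{hecke}.2, the projective monodromy of $\cH_a$ is strongly geometric. This completes the proof of Proposition~\ref{blocks}, and with it the proofs of Theorems \ref{main} and \ref{three}.

\vspace{.3in}
\centerline{\bf REFERENCES}
\medskip
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{1ex}

Andr\'e, Y. (1989). {\em G-Functions and Geometry}. Vieweg, Braunschweig.

Beilinson, A., Bernstein, J., Deligne, P. (1982). Faisceaux pervers. {\em Ast\'erisque}, 100.

Bell, J., Wibmer, M. (2026). A Gasch\"utz Lemma for linear algebraic groups with applications to the Riemann--Hilbert correspondence. arXiv:2610.38919.

Beukers, F., Heckman, G. (1989). Monodromy for the hypergeometric function ${}_nF_{n-1}$. {\em Invent. Math.}, 95:325--354.

Cook, W. J., Mitschi, C., Singer, M. F. (2005). On the constructive inverse problem in differential Galois theory. {\em Comm. Algebra}, 33:3639--3665.

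Deligne, P. (1970). {\em \'Equations diff\'erentielles \`a points singuliers r\'eguliers}, volume 163 of {\em Lecture Notes in Mathematics}. Springer, Berlin.

Deligne, P. (1971). Th\'eorie de Hodge II. {\em Publ. Math. IH\'ES}, 40:5--57.

Dettweiler, M., Reiter, S. (2010). Rigid local systems and motives of type $G_2$. {\em Compos. Math.}, 146:929--963.

F\ae rgeman, J. (2024). Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands. arXiv:2405.18268.

Feng, R., Wibmer, M. (2022). Differential Galois groups, specializations and Matzat's conjecture. arXiv:2209.01581.

Guralnick, R. M. (1998). Some applications of subgroup structure to probabilistic generation and covers of curves. In {\em Algebraic Groups and their Representations}, pages 301--320. Kluwer, Dordrecht.

Hartmann, J. (2005). On the inverse problem in differential Galois theory. {\em J. Reine Angew. Math.}, 586:21--44.

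Heinloth, J., Ng\^o, B. C., Yun, Z. (2013). Kloosterman sheaves for reductive groups. {\em Ann. of Math.}, 177:241--310.

Jakob, K., Yun, Z. (2022). Euphotic representations and rigid automorphic data. {\em Selecta Math.}, 28.

Kamgarpour, M., Xu, D., Yi, L. (2023). Hypergeometric sheaves for classical groups via geometric Langlands. {\em Trans. Amer. Math. Soc.}, 376. arXiv:2201.08063.

Kamgarpour, M., Yi, L. (2021). Geometric Langlands for hypergeometric sheaves. {\em Trans. Amer. Math. Soc.}, 374. arXiv:2006.10870.

Katz, N. (1990). {\em Exponential Sums and Differential Equations}. Princeton University Press, Princeton.

Kr\"amer, T., Litt, D., Maculan, M. (2026). $E_6$-local systems from cubic threefolds. arXiv:2604.20970.

Lafforgue, V. (2018). Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale. {\em J. Amer. Math. Soc.}, 31:719--891.

Lafforgue, V., Zhu, X. (2018). D\'ecomposition au-dessus des param\`etres de Langlands elliptiques. arXiv:1811.07976.

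Loeser, F., Sabbah, C. (1991). \'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes. {\em Comment. Math. Helv.}, 66:458--503.

Mirkovi\'c, I., Vilonen, K. (2007). Geometric Langlands duality and representations of algebraic groups over commutative rings. {\em Ann. of Math.}, 166:95--143.

Mitschi, C., Singer, M. F. (1996). Connected linear groups as differential Galois groups. {\em J. Algebra}, 184:333--361.

Mitschi, C., Singer, M. F. (2002). Solvable-by-finite groups as differential Galois groups. {\em Ann. Fac. Sci. Toulouse}, XI(3):403--423.

Mochizuki, T. (2007). Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules. {\em Mem. Amer. Math. Soc.}, 185.

Pressley, A., Segal, G. (1986). {\em Loop Groups}. Oxford University Press, Oxford.

Serre, J.-P. (1994). Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $\ell$-adiques. In {\em Motives}, volume 55, part 1 of {\em Proc. Sympos. Pure Math.}, pages 377--400.

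Tretkoff, C., Tretkoff, M. (1979). Solution of the inverse problem of differential Galois theory in the classical case. {\em Amer. J. Math.}, 101:1327--1332.

Yun, Z. (2014a). Motives with exceptional Galois groups and the inverse Galois problem. {\em Invent. Math.}, 196:267--337.

Yun, Z. (2014b). Rigidity in automorphic representations and local systems. In {\em Current Developments in Mathematics 2013}, pages 73--168. International Press, Somerville.
\par}

\end{document}
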